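# The cover time of a directed graph: an entropy formula and a deterministic approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a variational formula for the cover time of an arbitrary irreducible Markov chain on $n$ states, and a deterministic polynomial-time algorithm of the same accuracy. The error is $O(\varepsilon t_{\rm cov})+O_\varepsilon(t_{\rm hit}\log\log n)$. This yields an $O(\log\log n)$-approximation for every strongly connected directed graph, improving Matthews' factor $\log n$. It also yields sharp asymptotics whenever $t_{\rm cov}\gg t_{\rm hit}\log\log n$.

## 1. Introduction

Let $P$ be an irreducible Markov chain on a set $V$ of $n\ge3$ states, such as simple random walk on a strongly connected directed graph. Let $\pi$ be its stationary distribution, $H(x,y)$ its mean hitting times, and $h=t_{\rm hit}=\max H(x,y)$. The *cover time* $t_{\rm cov}$ is the expected time to visit every state, from the worst starting state.

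Aksoy, Chung and Peng [2] showed that on a directed graph $\max\pi/\min\pi$ can be as large as $(\frac23+o(1))(n-1)!$. Such extreme values matter because they govern the time scales of the walk. In several models of random directed graphs they determine the cover time [5, 6, 7]. We ask what determines the cover time of an *arbitrary* directed graph. Unlike $\pi$ and $H$, which come from linear algebra, it is #P-hard to compute exactly [1].

**Previous results.** Matthews [14] proved in 1988 that $h\le t_{\rm cov}\le h(1+\log n)$. Much more is known for *reversible* chains.

- Kahn, Kim, Lovász and Vu [11] gave a deterministic $O((\log\log n)^2)$-approximation.
- Ding, Lee and Peres [9] obtained a constant factor using the Gaussian free field, answering a question of Aldous and Fill [3].
- Ding [8] and Zhai [17] showed that the Gaussian formula is asymptotically exact when $h=o(t_{\rm cov})$. Meka's algorithm [15] evaluates it.

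The Gaussian formula fails without reversibility. On the directed cycle all commute times equal $n$, so it predicts order $n\log n$, while $t_{\rm cov}=n-1$. Upper bounds for non-reversible chains appear in [10, 12]. To my knowledge, Matthews' bound has remained the best deterministic approximation for directed graphs, and no general asymptotic formula was known.

**New results.** Section 2 defines an entropy functional $\Gamma_\varepsilon$. Informally, a state can stay unvisited if the walk can avoid it while leaking only about $\log\lambda$ nats to an observer who samples the walk $\lambda$ times per hitting time, for every $\lambda$.

**Theorem 1.** There is an absolute constant $C$ such that the following holds. If $1/\varepsilon\ge100$ is an integer, there is $C_\varepsilon$ such that every irreducible chain satisfies
$$|t_{\rm cov}-h\,\Gamma_\varepsilon|\le C\varepsilon\, t_{\rm cov}+C_\varepsilon\, h\log\log n .$$
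Moreover, for fixed $\varepsilon$ and rational $P$, a deterministic polynomial-time algorithm computes a number $\hat t$ with $|t_{\rm cov}-\hat t|$ obeying the same bound.

**Corollary 2.** In deterministic polynomial time, the cover time of a strongly connected directed graph can be approximated within a factor

1. $O(\log\log n)$, always;
2. $O(1)$, if $t_{\rm cov}=\Omega(h\log\log n)$;
3. $1+\eta$, for any fixed $\eta>0$, if $t_{\rm cov}/(h\log\log n)\to\infty$.

For the corollary, output $\hat t+C_\varepsilon h\log\log n$. No assumption is made on degrees, mixing or the ratio $\max\pi/\min\pi$.

The additive term is of optimal order for this formula (Section 9). I do not obtain a constant-factor algorithm in the remaining range $t_{\rm cov}=o(h\log\log n)$. For reversible chains in that range, [9, 17] are stronger.

The proof uses no isomorphism theorem. It borrows four ideas:

- flows and second moments, from percolation on trees [13];
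- an entropy argument for harmonic functions, as in [4];
- the nested log-Laplace recursion of spin-glass theory;
- a Foster-type inequality, as in [16].

The versions needed are proved below.

## 2. The formula

Run the chain in continuous time at rate one. This does not change $H$ or $t_{\rm cov}$. Fix $o\in V$, and let the local time $L^x$ be the time spent at $x$ divided by $h\pi(x)$.

A **round** is the chain started at $o$ and killed at rate one per unit of $L^o$. Concatenating independent rounds recovers the original chain. Let $R$ be the set of states visited by a round.

Let $g(x,y)$ be the expected total $L^y$ for the killed chain started at $x$. The standard occupation identities [3, Chapter 2] give
$$g(x,y)=1+\frac{H(x,o)+H(o,y)-H(x,y)}h\in[1,3].$$
So a round has mean length $h$, and
$$\mathbb EL^y=1,\qquad \mathbb P(y\in R)=1/g(y,y)\ge1/3.$$
Put
$$\kappa(x,y)=\frac{H(x,y)+H(y,x)}h=g(x,x)+g(y,y)-g(x,y)-g(y,x).$$
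For the unkilled chain started at $x$, the local time at $x$ before hitting $y$ is exponential with mean $\kappa(x,y)$.

Fix a nonempty set $B\subseteq V$, and let $b=|B|$. Place Poisson **marks** along the round, with labels in $(0,\infty)$. Marks with label at most $\lambda$, called $\lambda$-marks, fall at each $x\in B$ at rate $\lambda/b$ per unit of $L^x$. A round has $\lambda$ such marks on average.

Let $\mathcal F_\lambda$ be generated by the ordered list of states and labels of the $\lambda$-marks. Their times are not recorded. Let $\mathcal F_\infty$ be generated by the whole marked round. For a law $Q$ on marked rounds, let $D_\lambda(Q)$ be its relative entropy with respect to the true law, restricted to $\mathcal F_\lambda$.

Let $g_\lambda(x,y)$ be the expected $L^y$, starting from $x$, before the first $\lambda$-mark or death. For $x\in B$, set
$$d_x(\lambda)=\lambda g_\lambda(x,x)\quad(1\le\lambda\le n^2),\qquad d_x(\lambda)=d_x(n^2)\quad(n^2<\lambda\le\infty).$$

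**Definition.** A state $x\in B$ is **$m$-hidden in $B$** if some law $Q$ with $Q(x\in R)=0$ satisfies
$$D_\lambda(Q)\le\varepsilon^2+\frac{\log(1+d_x(\lambda))}m\qquad\text{for all }\lambda\in[1,\infty].$$
With $\sup\emptyset=0$, define
$$\Gamma_\varepsilon=\sup\{m>0:\text{ for some }B,\text{ at least half of the states of }B\text{ are }m\text{-hidden in }B\}.$$

Any such $Q$ has $D_\infty(Q)\ge\log(3/2)$. Since $d_x\le n$ by (F4) below, $\Gamma_\varepsilon\le3\log n$ for $n\ge4$.

### Segments

The $\lambda$-marks cut a round into **$\lambda$-segments**. The **type** of a segment is its pair of endpoints $e=(u,v)\in(B\cup\{\dagger\})^2$, where $\dagger$ denotes birth or death. Let $c_\lambda(e)$ be the expected number of segments of type $e$ in a round. Let $q_x(e)$ be the probability that such a segment visits $x$.

A reversed round is a round of the time-reversed chain with the same killing rate. Let $K_x^\lambda$ be the law of the endpoint of a segment started at $x$, and let $K_x^{*\lambda}$ be its analogue for the reversed chain. We use four facts.

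**(F1)** Given $\mathcal F_\lambda$, the segments are independent. The law of each, including its finer marks, depends only on its type. This is the Markov property.

**(F2)** For $x,y\in B$,
$$K^\lambda_x(y)=\tfrac\lambda b\, g_\lambda(x,y)=K_y^{*\lambda}(x)\le3\lambda/b,\qquad c_\lambda(x,v)=\tfrac\lambda bK_x^\lambda(v).$$
A round has at most one last mark and one first mark. Hence $K_x^\lambda(\dagger)$ and $K_x^{*\lambda}(\dagger)$ each average at most $1/\lambda$ over $x\in B$.

**(F3)** Each segment that visits $x$ leaves there an exponential local time of mean $g_\lambda(x,x)$. So the expected number of such segments in a round is $\rho_x(\lambda)=1/g_\lambda(x,x)$. The Markov property at $x$, applied forwards and backwards, gives
$$c_\lambda(u,v)\,q_x(u,v)=\rho_x(\lambda)\,K_x^{*\lambda}(u)\,K_x^\lambda(v).$$

**(F4)** The function $d_x$ is nondecreasing, $d_x(2\lambda)\le2d_x(\lambda)$, and $\frac12\le d_x(\lambda)\le\min(b,3\lambda)$.

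To see this, note that $\rho_x(\lambda)$ is the rate, per unit of $L^x$, of a mark or death either at $x$ or during an excursion from $x$. It therefore has the form
$$\frac1{g(x,x)}+\frac\lambda b+\int(1-e^{-\lambda t})\,\nu(dt),$$
which is positive, increasing and concave. This gives the first two claims. The bounds follow from $\rho_x(\lambda)\le\lambda+1$ and (F2).

**Conventions.** Fix $\varepsilon$. We may assume $n\ge n_0(\varepsilon)$, since smaller $n$ are absorbed by $C_\varepsilon$. In Sections 4–8,
$$m_0\le m\le4\log n,\qquad m_0=\lceil C'_\varepsilon\log\log n\rceil .$$
We take $C'_\varepsilon$ so large that every $O_\varepsilon(\log\log n)$ term below is as small a multiple of $m$ as required. Norms of measures are $\ell^1$ norms.

## 3. Concentration

Let $M(U)$ be the number of rounds needed to cover $U\subseteq V$, and let $T(U)=\mathbb EM(U)$. From any state, the expected remaining length of a round lies in $[h,2h]$. Changing the starting state changes the expected cover time by at most $h$. Wald's identity therefore gives
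$$t_{\rm cov}\le hT(V)\le t_{\rm cov}+2h.\tag{1}$$

We use Kac's moment inequality. Let $Z=\sum_j\Delta_j$ have nonnegative adapted terms. Suppose that, given the history through step $j$, the expectation of $\sum_{i\ge j}\Delta_i$ is always at most $a$. Then
$$\mathbb EZ^r\le r!\,a^{r-1}\,\mathbb EZ.\tag{2}$$
This follows from $Z^r\le r!\sum_{j_1\le\dots\le j_r}\Delta_{j_1}\cdots\Delta_{j_r}$ by successive conditioning.

**Lemma 3.** For every $U\subseteq V$, we have $\mathbb E\,e^{\varepsilon(1-3\varepsilon)M(U)}\le e^{\varepsilon T(U)}$.

*Proof.* For nonempty $U$, the variable $Z=T(U)-T(U\setminus R)$ is nonnegative and has mean one.

Let $R_x$ be the range of the killed chain started at $x$. A round hits $x$ with probability at least $1/3$, and then contains a copy of $R_x$. Hence
$$\mathbb E[T(U')-T(U'\setminus R_x)]\le3\qquad\text{for all }U'\text{ and }x.$$
Write $Z$ as the sum of the drops caused by the successive states of the round. Then (2) gives $\mathbb EZ^2\le6$, so
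$$\mathbb Ee^{-\varepsilon Z}\le1-\varepsilon+3\varepsilon^2\le e^{-\varepsilon(1-3\varepsilon)}.$$
Let $U_j$ be the part of $U$ still unvisited after $j$ rounds. Then $\exp(\varepsilon T(U_j)+\varepsilon(1-3\varepsilon)j)$, stopped at $M(U)$, is a supermartingale. Apply Fatou's lemma. ∎

Markov's and Jensen's inequalities now give
$$T(U)\ge(1-3\varepsilon)r-\varepsilon^{-1}\log\frac1{\mathbb P(M(U)\ge r)},\tag{3}$$
$$(1-3\varepsilon)\,T(U_1\cup\dots\cup U_N)\le\max_iT(U_i)+\varepsilon^{-1}\log N.\tag{4}$$

## 4. The lower bound

**Proposition 4.** If at least half of the states of $B$ are $m$-hidden in $B$, then $T(V)\ge(1-15\varepsilon)m$.

*Proof.* Let $J=\lfloor\log_2n^2\rfloor$. In this proof, index $j\le J$ refers to $\lambda=2^j$, and index $J+1$ refers to $\lambda=\infty$. Write $d_{x,j}$ for the corresponding value of $d_x$. Write $\mathcal H_j$ for the corresponding observations of all the rounds under consideration.

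**Step 1: from entropy bounds to density bounds.** We find an integer $m'\in[(1-5\varepsilon)m,m]$ and, for each hidden $x$, a function $G_x\ge0$ of $m'$ rounds such that
$$G_x=0\text{ if }x\text{ is visited},\qquad \mathbb EG_x\ge e^{-3\varepsilon^2m},\qquad \mathbb E[G_x\mid\mathcal H_j]\le d_{x,j}\ \text{ for all }j.\tag{5}$$

Let $Q$ witness that $x$ is hidden. Take $p=\lfloor(1-3\varepsilon)\varepsilon^2m\rfloor$ blocks, each consisting of $\varepsilon^{-2}$ independent $Q$-rounds. Let $Y_{ij}$ be the positive part of the log-likelihood ratio of block $i$ at index $j$. The negative part has $Q$-mean at most one, so
$$\sum_i\mathbb E_QY_{ij}\le(1-3\varepsilon)s_j,\qquad s_j:=2\varepsilon^2m+\log(1+d_{x,j})\in[1,2\log n].$$

Split the indices into $O_\varepsilon(\log\log n)$ groups, within each of which $s_j$ varies by a factor at most $1+\varepsilon$. For a group with largest index $j$ and smallest value $s$, consider the constraint $\sum_iY_{ij}\le s$. Its left side has mean at most $(1-\varepsilon)s$.

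If at least $r$ blocks must be deleted to meet this constraint, then $\sum_i\min(Y_{ij},s/r)\ge s$. By Chernoff's bound, this has probability at most $e^{-\varepsilon^2r/2}$. So the expected number of deletions needed for all the groups together is $O_\varepsilon(\log\log n)$.

With probability at least $1/2$, therefore, some $p'=\lceil(1-\varepsilon)p\rceil$ blocks meet every constraint. By symmetry, the event $E$ that the first $p'$ blocks do so has $Q$-probability at least $2^{-p-1}$.

Let $m'=p'\varepsilon^{-2}$, and let $\Lambda$ be the likelihood ratio of these $m'$ rounds. At the largest index $j$ of each group, $\mathbb E[\Lambda1_E\mid\mathcal H_j]\le e^s$. The tower property extends this bound to the rest of the group. Since $1+d_{x,j}\le3d_{x,j}$, the function $G_x=\frac13e^{-2\varepsilon^2m}\Lambda1_E$ satisfies (5).

**Step 2: weights that depend only on segments near $x$.** From now on we use $m'$ rounds of the true chain. For $j\le J$, let $\omega_j$ be the multiset of types of the $2^j$-segments. Let $\omega_{J+1}$ be the multiset of the $2^J$-segments themselves. By (F1), $\omega_{j+1}$ arises by refining the members of $\omega_j$ independently.

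For any finite multiset $\omega$, define
$$\phi_{x,J+1}(\omega)=d_{x,J+1}\,1\{\text{no member of }\omega\text{ visits }x\},$$
$$\phi_{x,j}(\omega)=\min\{d_{x,j},\ \mathbb E\,\phi_{x,j+1}(\text{refinement of }\omega)\}.$$
Let $q_x(\omega')$ be the probability that at least one of a family of independent segments with types $\omega'$ visits $x$. Then
$$(1-q_x(\omega'))\,\phi_{x,j}(\omega)\le\phi_{x,j}(\omega+\omega')\le\phi_{x,j}(\omega).\tag{6}$$
Indeed, both inequalities hold at index $J+1$. They are preserved by independent refinement and by taking a minimum with a constant.

Put $\Phi_{x,j}=\phi_{x,j}(\omega_j)$. Backward induction and (5) give $\Phi_{x,j}\ge\mathbb E[G_x\mid\mathcal H_j]$. With $0/0=0$, define the martingale
$$W_{x,0}=\Phi_{x,0},\qquad W_{x,j+1}=W_{x,j}\,\frac{\Phi_{x,j+1}}{\mathbb E[\Phi_{x,j+1}\mid\mathcal H_j]}.$$
By induction, $W_{x,j}\le\Phi_{x,j}\le d_{x,j}$.

Let $W_j=b^{-1}\sum_{x\text{ hidden}}W_{x,j}$. Then $W_0\le3$ and $\mathbb EW_j\ge\frac12e^{-3\varepsilon^2m}$. If $W_{J+1}>0$, some state is unvisited.

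**Step 3: the second moment.** Fix $j\le J$, put $\lambda=2^j$, and condition on $\mathcal H_j$. Let $\gamma_i'$ be an independent resampling of the $i$-th segment, and let $\omega_i'$ be its refinement. By (6), substituting it lowers $W_{j+1}$ by at most $b^{-1}\sum_xW_{x,j+1}\,q_x(\omega'_i)$. The one-sided Efron–Stein inequality and Jensen's inequality give
$$\mathbb E(W_{j+1}-W_j)^2\le\mathbb E\sum_iA_i^2,\qquad A_i=\frac1b\sum_xW_{x,j+1}\,1\{x\in\gamma_i'\}.$$

By (F2) and (F4),
$$A_i\le2Z_i,\qquad Z_i:=\sum_{y\in B\cap\gamma'_i}K_y^\lambda(y).$$
For a segment started at any state $z$, the sum defining $Z_i$ has mean
$$\sum_{y\in B}\frac{g_\lambda(z,y)}{g_\lambda(y,y)}K^\lambda_y(y)=\sum_{y\in B}K_z^\lambda(y)\le1.$$
By (2), its $r$-th moment is at most $r!$. Unconditionally, the family $(\gamma_i')$ has the law of the original segments, whose expected number is at most $m'(n^2+1)$. So the terms with $Z_i>12\log n$ contribute $O(1)$ in total.

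The other terms contribute at most
$$24\log n\cdot\frac1b\sum_x\mathbb E[W_{x,j}N_x],\qquad N_x:=\sum_{e\in\omega_j}q_x(e).$$
Now $W_{x,j}\le n\,\mathbb P(x\text{ unvisited}\mid\mathcal H_j)\le ne^{-N_x}$. Hence $W_{x,j}N_x\le2W_{x,j}\log n+1$. Since $\mathbb EW_{x,j}\le3$, we obtain $\mathbb E(W_{j+1}-W_j)^2=O(\log^2n)$.

Summing over $j$ gives $\mathbb EW_{J+1}^2=O(\log^3n)$. Therefore
$$\mathbb P(M(V)>m')\ge\frac{(\mathbb EW_{J+1})^2}{\mathbb EW_{J+1}^2}\ge e^{-7\varepsilon^2m}.$$
Now apply (3). ∎

## 5. Certificates

We show next that a state which is not hidden has a computable certificate of this fact. Keep $B$ fixed, and define
$$\lambda_0=\lceil\log n\rceil^{1000/\varepsilon^2},\qquad\lambda_{k+1}=\lceil\lambda_k^{1+\varepsilon}\rceil,\qquad\delta_k=\lambda_k^{-\varepsilon/100},\qquad S_k=(1+3\varepsilon)\log\lambda_k.$$
Also set $\lambda_{-1}=0$ and $\delta_{-1}=1$. From now on *level $k$* refers to $\lambda_k$, and we write $c_k$, $K^k_x$ and $K_x^{*k}$. A segment of level $-1$ is a whole round. Let $k_*=O_\varepsilon(\log\log n)$ be the largest $k$ with $\lambda_k\le n^2$.

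The **depth** of $x\in B$ is the least $\ell\ge0$ with $g_{\lambda_\ell}(x,x)\le\delta_\ell$. Since $g_\lambda(x,x)\le n/\lambda$, we have $\ell\le k_*$.

A **weight vector** for $x$ is a vector $u=(u_0,\dots,u_\ell)$ of integers, each at least $400/\varepsilon$. Define $\beta_0\le\dots\le\beta_\ell$ by
$$\frac1{\beta_k}=\sum_{j=k}^\ell\frac{u_j}{S_j}.$$
For any numbers $z_j$ we then have
$$\sum_{k=0}^\ell\frac{u_k}{S_k}\sum_{j=0}^k\beta_jz_j=\sum_{j=0}^\ell z_j.\tag{7}$$

For $k=\ell-1,\dots,-1$, define a score for level-$k$ segments $\gamma$, and two functions of their types, as follows.

- If $k=\ell-1$, the score is $1\{x\in\gamma\}$.
- If $k<\ell-1$, the score is the sum of $f_{x,k+1}$ over the level-$(k+1)$ subsegments of $\gamma$.

In both cases set
$$a_{x,k}(e)=1-\mathbb E[e^{-\beta_{k+1}\,{\rm score}}\mid\text{type }e],\qquad f_{x,k}(e)=\min\Big\{1,\ \frac{-\log(1-a_{x,k}(e))}{\beta_{k+1}}\Big\}.$$
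Thus $f_{x,-1}$ is a number in $[0,1]$. The **margin** of $(x,u)$ is $mf_{x,-1}-\sum_ku_k$.

**Lemma 5.** If every weight vector for $x$ has margin less than $2\varepsilon^4m$, then $x$ is $(1-8\varepsilon)m$-hidden in $B$.

*Proof.* Let $\mathcal G_k=\mathcal F_{\lambda_k}$ for $k<\ell$, and let $\mathcal G_\ell=\mathcal F_\infty$. Write $D^k$ for relative entropy on $\mathcal G_k$. Given $u$, set
$$F_\ell=1\{x\in R\},\qquad F_{k-1}=-\beta_k^{-1}\log\mathbb E[e^{-\beta_kF_k}\mid\mathcal G_{k-1}].$$
Each $F_k$ lies in $[0,1]$. For $k<\ell$, backward induction shows that $F_k$ is at most the sum of $f_{x,k}$ over the level-$k$ segments. The induction uses (F1) and the inequality $\min(1,\sum t_i)\le\sum\min(1,t_i)$. In particular, $F_{-1}\le f_{x,-1}$.

Let $Q_u$ have density $\prod_{k=0}^\ell e^{\beta_k(F_{k-1}-F_k)}$. The $k$-th factor is $\mathcal G_k$-measurable and has conditional mean one given $\mathcal G_{k-1}$. So (7) gives
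$$Q_u(x\in R)+\sum_k\frac{u_k}{S_k}D^k(Q_u)=F_{-1}.$$
For real $v_k\ge0$, take $u_k=\lceil v_k\rceil+400/\varepsilon$. By the hypothesis, $Q=Q_u$ then satisfies
$$mQ(x\in R)+\sum_kv_k\Big(\frac{mD^k(Q)}{S_k}-1\Big)\le3\varepsilon^4m.\tag{8}$$

We claim that a single law $Q$ satisfies
$$Q(x\in R)<4\varepsilon^4,\qquad D^k(Q)<(1+\varepsilon)S_k/m\quad\text{for all }k.$$
Otherwise, convexity of relative entropy and the separation theorem give a nonzero nonnegative vector $(v_*,v)$ such that every $Q$ of finite entropy satisfies
$$v_*m\big(Q(x\in R)-4\varepsilon^4\big)+\sum_kv_k\Big(\frac{mD^k(Q)}{S_k}-1-\varepsilon\Big)\ge0.$$
If $v_*>0$, scale so that $v_*=1$. If $v_*=0$, scale so that $\varepsilon\sum v_k>3\varepsilon^4m$. Either case contradicts (8).

Let $Q'=Q(\cdot\mid x\notin R)$ and $t=Q(x\in R)$. The entropy inequality for mixtures gives $(1-t)D^k(Q')\le D^k(Q)+{\rm Ent}(t,1-t)$, where Ent is Shannon entropy. Hence
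$$D^k(Q')\le\varepsilon^2/2+(1+2\varepsilon)S_k/m.$$

If $\lambda\le\lambda_0$ or $\ell=0$, then $D_\lambda(Q')\le D^0(Q')\le\varepsilon^2$, because $S_0=O_\varepsilon(\log\log n)$.

Otherwise, let $k\le\ell$ be largest with $\lambda_{k-1}<\lambda$. Then $D_\lambda\le D^k$. By (F4) and the definition of depth, $d_x(\lambda)\ge\lambda_{k-1}^{1-\varepsilon/100}$, so $S_k\le(1+5\varepsilon)\log d_x(\lambda)$. Thus
$$D_\lambda(Q')\le\varepsilon^2+(1+8\varepsilon)\frac{\log d_x(\lambda)}m,$$
which proves the lemma. ∎

## 6. Most states have few distinct descriptions

For most $x$, the function $f_{x,k}$ is close to one of only $\lambda_k^{1+2\varepsilon}$ functions. An exponent this close to one is what makes the upper bound match the lower bound.

For $x,y\in B$, define the pseudometric
$$\Delta_k(x,y)=\|K_x^k-K_y^k\|+\|K_x^{*k}-K_y^{*k}\|,$$
and set $\Delta_k(x,\dagger)=4$. Call $x$ **regular** if
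$$\sum_y\big(K_x^{k+1}(y)+K_x^{*(k+1)}(y)\big)\Delta_k(x,y)\le\delta_k^{40}\qquad(0\le k<k_*).\tag{9}$$

**Lemma 6.** At least three quarters of the states of $B$ are regular.

*Proof.* Fix $k$. Write $K=K^k$, $K'=K^{k+1}$ and $p=\lambda_k/\lambda_{k+1}\le\delta_k^{100}$. Each level-$(k+1)$ mark is independently a level-$k$ mark with probability $p$. Thus
$$K_x=\sum_yK'_x(y)\tilde K_y,\qquad\text{where }\tilde K_y=p1_y+(1-p)K_y\text{ and }\tilde K_\dagger=1_\dagger.$$
By concavity, ${\rm Ent}(\tilde K_y)\ge(1-p){\rm Ent}(K_y)$. Using (F2),
$$\begin{aligned}\frac1b\sum_{x,y}K'_x(y)\,{\rm KL}(\tilde K_y\|K_x)&=\frac1b\sum_{y\in B}\Big[{\rm Ent}(K_y)-\big(1-K_y^{*(k+1)}(\dagger)\big){\rm Ent}(\tilde K_y)\Big]\\&\le2p\log(n+1).\end{aligned}$$
Pinsker's inequality and the bound $\|\tilde K_y-K_y\|\le2p$ give
$$\frac1b\sum_{x,y\in B}K'_x(y)\|K_x-K_y\|=O(\sqrt{p\log n}).$$

The same holds for the reversed chain. Since $K^{k+1}_x(y)=K_y^{*(k+1)}(x)$, exchanging $x$ and $y$ bounds the two mixed sums as well. By (F2), the terms with $y=\dagger$ contribute at most $8p$.

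So the left side of (9) averages $O(\delta_k^{50}\sqrt{\log n})$ over $B$. By Markov's inequality, the fraction of irregular states is $O(\sum_k\delta_k^{10}\sqrt{\log n})=o(1)$. ∎

**Lemma 7.** Fix $\ell$, a weight vector $u$ with $\sum u_j\le m$, and $0\le k<\ell$. The regular states of depth $\ell$ can be split into at most $\lambda_k^{1+2\varepsilon}$ parts such that, for $x,y$ in the same part,
$$\sum_ec_k(e)\,|f_{x,k}(e)-f_{y,k}(e)|\le\delta_k.$$

*Proof.* Write $\delta=\delta_k$, and let $\nu_x$ be the measure $c_ka_{x,k}$ on types. We first show that
$$a_{x,k}\le q_x,\qquad\big\|\nu_x-\|\nu_x\|\,K_x^{*k}\otimes K_x^k\big\|\le6\delta^{38}.\tag{10}$$
For $k=\ell-1$ we have $a_{x,k}=(1-e^{-\beta_\ell})q_x$, and (F3) applies.

For smaller $k$, use backward induction. Colour each level-$(k+1)$ segment red, independently, with probability
$$1-e^{-\beta_{k+1}f_{x,k+1}}\le a_{x,k+1}\le q_x,$$
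evaluated at its type. Then $a_{x,k}(e)$ is the probability that a segment of type $e$ contains a red subsegment. This gives $a_{x,k}\le q_x$.

Decompose such a segment at the endpoint $y$ of its first red subsegment. The Markov property gives $\nu_x=\sum_y\sigma_y\otimes\tilde K_y$ for some measures $\sigma_y$. The mass of $\sigma_y$ is at most the expected number of red subsegments ending at $y$. By (F3), and because $k+1<\ell$, this is at most
$$\delta_{k+1}^{-1}K_x^{k+1}(y)\le\delta^{-2}K_x^{k+1}(y).$$
Regularity therefore gives $\|\nu_x-\sigma\otimes K_x^k\|\le3\delta^{38}$, where $\sigma$ is the first marginal of $\nu_x$.

The same argument in reversed time, followed by taking first marginals, gives $\big\|\sigma-\|\nu_x\|K_x^{*k}\big\|\le3\delta^{38}$. This proves (10). Note also that $\|\nu_x\|\le\rho_x(\lambda_k)\le\delta^{-1}$.

By (9), $K_x^{k+1}$ gives mass at least $1/2$ to the $\Delta_k$-ball of radius $2\delta^{40}$ about a regular state $x$. By (F2), this ball contains at least $b/(6\lambda_{k+1})$ states. So a maximal $5\delta^{40}$-separated set of regular states has at most $6\lambda_{k+1}$ members. It yields a partition into that many parts, each of diameter at most $10\delta^{40}$.

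Subdivide each part according to the value of $\|\nu_x\|$, to within $\delta^3$. This leaves at most $6\lambda_{k+1}(\delta^{-4}+1)\le\lambda_k^{1+2\varepsilon}$ parts. Within a part, (10) gives
$$\|\nu_x-\nu_y\|\le12\delta^{38}+\delta^3+10\delta^{39}\le\delta^2.$$

Finally, $f_{x,k}$ is a Lipschitz function of $a_{x,k}$, with constant $e^{\beta_{k+1}}/\beta_{k+1}$. This is at most $\delta^{-1}$, since $\beta_{k+1}\le\varepsilon S_{k+1}/400\le\frac12\log(1/\delta)$ and $1/\beta_{k+1}\le m\le\delta^{-1/2}$. ∎

At the last level we use the commute distance instead.

**Lemma 8.** Let $\mathcal N$ be a set of states of depth $\ell$ with $\kappa(x,y)\ge4\delta_\ell$ for all distinct $x,y\in\mathcal N$. Then $|\mathcal N|\le\lambda_\ell$.

*Proof.* Let $G$ be the restriction of $g$ to $\mathcal N$, and let $A=G^{-1}$. Then $-A$ is the generator, in local-time units, of the killed chain watched on $\mathcal N$. For $x\ne y$, the entry $-A(x,y)$ is the expected number of its jumps from $x$ to $y$ in a round.

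The row sums of $A$ are killing rates. Its column sums are entrance probabilities, because $\mathbb EL^y=1$. Both are nonnegative and not all zero. By irreducibility, the symmetric part of $A$ is positive definite.

It follows that $A^{\mathsf T}A^{-1}$ is similar to $(I-N)(I+N)^{-1}$ for some skew-symmetric matrix $N$. The latter matrix is orthogonal, so its trace is at most $|\mathcal N|$. Expand $\kappa$ in terms of $g$, and discard the nonpositive terms coming from the row and column sums. This gives
$$\sum_{x\ne y}-A(x,y)\,\kappa(x,y)\le{\rm tr}(AG)+{\rm tr}(A^{\mathsf T}G)\le2|\mathcal N|.$$
So the watched chain makes at most $|\mathcal N|/(2\delta_\ell)$ jumps per round on average.

A segment visiting $r$ states of $\mathcal N$ contains at least $r-1$ such jumps. Hence
$$\frac{|\mathcal N|}{\delta_\ell}\le\sum_{x\in\mathcal N}\rho_x(\lambda_\ell)\le\lambda_\ell+1+\frac{|\mathcal N|}{2\delta_\ell},$$
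and $|\mathcal N|\le2\delta_\ell(\lambda_\ell+1)\le\lambda_\ell$. ∎

## 7. The upper bound

**Proposition 9.** Let $U\subseteq B$ consist of regular states of the same depth $\ell$. Suppose one weight vector $u$ has margin at least $\varepsilon^4m$ for every state of $U$, where $m$ is an integer. Then $T(U)\le(1+\varepsilon)m$.

*Proof.* We show that $m$ rounds cover $U$ with probability $1-o(1)$. Restarting after each failure then gives the claim.

Let $\mathcal N_\ell$ be a maximal subset of $U$ that is $4\delta_\ell$-separated in $\kappa$. For $k=\ell-1,\dots,0$, form $\mathcal N_k\subseteq\mathcal N_{k+1}$ by keeping one state from each part of Lemma 7 that meets $\mathcal N_{k+1}$. By Lemmas 7 and 8, $|\mathcal N_k|\le\lambda_k^{1+2\varepsilon}$ for all $k$. Each $x_\ell\in\mathcal N_\ell$ has successive representatives $x_{\ell-1},\dots,x_0$.

For $k<\ell$, let $Y_k(x)$ be the sum of $f_{x,k}$ over the level-$k$ segments of the $m$ rounds. Thus $Y_{-1}(x)=mf_{x,-1}$. Let $Y_\ell(x)$ be the number of level-$(\ell-1)$ segments that visit $x$.

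**Changing level.** The variable
$$I_k=\sum_{j=0}^k\beta_j\big(Y_{j-1}(x_j)-Y_j(x_j)\big)$$
depends on the chain of representatives only through $x_k$. By (F1) and the definition of $f$, the conditional mean of $e^{-\beta_jY_j(x)}$ given the level-$(j-1)$ marks is at most $e^{-\beta_jY_{j-1}(x)}$. Hence $\mathbb Ee^{I_k}\le1$.

Outside an event of probability $\sum_k\lambda_k^{-\varepsilon}=o(1)$, we therefore have $I_k\le S_k$ for all $k$ and all $x_k$. By (7),
$$\sum_{j=0}^\ell\big(Y_{j-1}(x_j)-Y_j(x_j)\big)\le\sum_ku_k.\tag{11}$$

**Changing representative.** Fix $0\le k<\ell$ and $x_{k+1}$. Let $\xi_i\in[0,1]$ be the value of $|f_{x_k,k}-f_{x_{k+1},k}|$ on the $i$-th level-$k$ segment. By Lemma 7, each round contributes at most $\delta_k$ to $\mathbb E\sum\xi_i$.

From any state, the expected number of further marks at a given $y$ in the current round is at most $3\lambda_k/b$. So, given the history through segment $i$, (F2) bounds the expectation of $\sum_{j\ge i+2}\xi_j$ by $(m+3)\delta_k$.

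Put $z=\delta_k^{-1/2}$. Expanding a product over the indices of one parity gives
$$\mathbb E\,z^{\sum\xi_i}\le\mathbb E\prod(1+z\xi_i)\le\sum_{r\ge0}\big(z(m+3)\delta_k\big)^r\le2.$$
So the sum over both parities exceeds $1200/\varepsilon$ with probability at most $4\lambda_k^{-3}$. There are at most $\lambda_k^2$ choices of $x_{k+1}$. With probability $1-o(1)$, then, every chain of representatives satisfies
$$|Y_k(x_k)-Y_k(x_{k+1})|\le1200/\varepsilon\qquad(0\le k<\ell).\tag{12}$$

Combining (11) and (12), every $x_\ell\in\mathcal N_\ell$ has
$$Y_\ell(x_\ell)\ge mf_{x_0,-1}-\sum_ku_k-\frac{1200\,\ell}\varepsilon\ge\frac{\varepsilon^4m}2.$$

**From the net to all of $U$.** Put $s=8\delta_\ell\log n$. The choice of $\lambda_0$ ensures that $s/\delta_{\ell-1}\le\lambda_\ell^{-\varepsilon^2/200}$.

In an infinite sequence of rounds, the successive level-$(\ell-1)$ segments visiting $x\in\mathcal N_\ell$ leave independent exponential local times at $x$. Their mean is at least $\delta_{\ell-1}$. So the first $r=\lceil\varepsilon^4m/2\rceil$ of them are all below $s$ with probability at most $\lambda_\ell^{-r\varepsilon^2/200}\le\lambda_\ell^{-2}$. With probability $1-o(1)$, every state of $\mathcal N_\ell$ therefore has local time at least $s$ after $m$ rounds.

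Every $y\in U\setminus\mathcal N_\ell$ has some $x\in\mathcal N_\ell$ with $\kappa(x,y)<4\delta_\ell$. The probability that $L^x$ reaches $s$ before $y$ is visited is at most $e^{-s/\kappa(x,y)}\le n^{-2}$. A union bound over $y$ finishes the proof. ∎

## 8. The algorithm and the proof of Theorem 1

For an integer $m\in[m_0,4\log n]$, run the following test, starting from $B=V$.

1. Compute the depth of each $x\in B$, and decide whether $x$ is regular.
2. For each $x\in B$ and each weight vector with $\sum u_k\le m$, compute the margin to within $\varepsilon^4m/2$. *Accept* $x$ if some computed margin is at least $\frac32\varepsilon^4m$.
3. If fewer than $|B|/4$ states are both regular and accepted, the test *fails*. Otherwise remove those states from $B$ and repeat. The test *succeeds* when $B$ is empty.

**Suppose the test fails.** By Lemma 6, at least half of the current set $B$ is not accepted. Weight vectors with $\sum u_k>m$ have negative margin, so Lemma 5 applies to all these states. Thus
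$$\Gamma_\varepsilon\ge(1-8\varepsilon)m.$$
Since $\Gamma_\varepsilon\le3\log n$, the test must succeed at $m=\lfloor4\log n\rfloor$.

**Suppose the test succeeds.** There were $O(\log n)$ stages. Group the removed states by stage and by an accepting weight vector. The number of groups is at most
$$O(\log n)\sum_{\ell\le k_*}\binom m{\ell+1}\le e^{\varepsilon^2m}.$$
Proposition 9 applies to each group, so (4) gives
$$T(V)\le(1+6\varepsilon)m.$$

Let $m^*\ge m_0$ be the least integer at which the test succeeds, and output $\hat t=hm^*$. The two cases above and Proposition 4 give
$$T(V)\le(1+6\varepsilon)m^*,\qquad m^*\le m_0+\frac{\Gamma_\varepsilon}{1-8\varepsilon},\qquad\Gamma_\varepsilon\le m_0+\frac{T(V)}{1-15\varepsilon}.$$
So $T(V)$, $m^*$ and $\Gamma_\varepsilon$ agree up to $O(\varepsilon T(V)+m_0)$. With (1), this proves both error bounds.

**Running time.** The quantities $\pi$, $H$, $g_\lambda$, $K$, $K^*$, $c$ and $q$ are rational, and are obtained by solving linear systems of polynomial size. Depth and regularity can therefore be decided exactly. There are at most $2^m\le n^3$ weight vectors to examine.

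To compute $a_{x,k}$ from $f_{x,k+1}$, multiply each transition probability of the chain of level-$(k+1)$ marks by $e^{-\beta_{k+1}f_{x,k+1}}$. The sum over the intermediate marks of a level-$k$ segment is a geometric matrix series, so one matrix inversion suffices.

An error in $f_{x,k+1}$, measured in $L^1(c_{k+1})$, causes an error in $f_{x,k}$, measured in $L^1(c_k)$, at most $e^{\beta_{k+1}}$ times as large. Since $\sum_k\beta_k=O(\log n)$, it suffices to round to $O(\log n)$ bits at each step. The algorithm therefore runs in polynomial time. ∎

## 9. The additive term is necessary for the formula

**Proposition 10.** There are an absolute constant $c>0$ and arbitrarily large chains with $t_{\rm cov}=O(h)$ and $\Gamma_\varepsilon\ge c\log\log n$.

*Proof.* Let $N_k=2^{2^k}$ for $1\le k\le r$, and let $V=\{o,1,\dots,N_r\}$. For each $k$, split $\{1,\dots,N_r\}$ into $N_k$ equal intervals, called $k$-blocks.

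In each lap, delete every $k$-block independently with probability $N_k^{-2}$. Walk from $o$ through the surviving states in increasing order, and return to $o$. This is a Markov chain. A lap deletes nothing with probability at least $1/2$, so $t_{\rm cov}\asymp h\asymp n$. A round contains $O(1)$ laps on average.

Take $B=V$ and $x\ne o$. The first holding time at $x$ already gives $d_x(\lambda)\ge c_1\min(\lambda,n)$ for an absolute constant $c_1>0$.

Let $Q_k$ be the law under which the $k$-block of $x$ is deleted in every lap. Then $D_\infty(Q_k)=O(\log N_k)$. On $\mathcal F_\lambda$, the law $Q_k$ agrees with that of an ordinary round in which the $\lambda$-marks in this block are suppressed. The relative entropy of that suppression is the expected number of suppressed marks, so $D_\lambda(Q_k)\le\lambda/N_k$.

By convexity, $Q=r^{-1}\sum_kQ_k$ satisfies
$$D_\lambda(Q)\le\frac{O(1)}r\sum_k\min\Big(\log N_k,\frac\lambda{N_k}\Big)=O\Big(\frac{\log(1+d_x(\lambda))}r\Big).$$
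Thus every $x\ne o$ is $\Omega(r)$-hidden, and $r\asymp\log\log n$. ∎

In this example the formula spreads rare shortcuts fractionally over many rounds, although the real walk takes almost none. Whether the cover time of every directed graph admits a deterministic constant-factor approximation remains open.
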